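\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Intervals in the Distance Sets of Self-Similar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Let $K \subset \R^{d}$ be a self-similar set whose linear parts satisfy a generic aperiodicity condition. If $\dim K > 1/2$, we prove that every sufficiently small distance occurs in $K$. The exponent $1/2$ is sharp in every dimension.
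\end{abstract}

\maketitle

\section{Introduction}

The \emph{distance set problem} asks how large a set $B \subset \R^{d}$ has to be before $D(B) = \{|x - y| : x,y \in B\}$ is forced to be large. K. Falconer's conjecture \cite{Fa} says that $D(B)$ has positive length whenever $d \geq 2$ and $B$ is compact with Hausdorff dimension $\dim B > d/2$. After much partial progress, see \cite{GIOW}, a proof recently appeared in the preprint \cite{OAI}; see also \cite{ILLLR}. Intervals are harder to find. P. Mattila and P. Sj\"olin \cite{MS} proved that $D(B)$ contains one if $\dim B > (d + 1)/2$.

For planar self-similar sets $K$, T. Orponen \cite{Or} showed that positive length implies $\dim D(K) = 1$, and B. B\'ar\'any \cite{Ba} relaxed the hypothesis to $\dim K \geq 1$. Falconer and X. Jin \cite{FJ} obtained $\dim D(K) \geq \min\{1,\dim K\}$ in $\R^{d}$ in the presence of dense rotations. None of the results above gives a large distance set when $\dim K < 1$. However, $D(K)$ is an image of $K \times K$, so a count of dimensions only requires $\dim K \geq 1/2$. We show that, unless the similitudes are in arithmetic resonance, this count gives the true threshold, even for intervals.

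Let $K$ be generated by the similitudes $\psi_{j}(x) = r_{j}O_{j}x + b_{j}$, $1 \leq j \leq q$, where $q \geq 2$, $0 < r_{j} < 1$ and $O_{j} \in O(d)$. We call $K$ \emph{aperiodic} if the closed group generated by the matrices $r_{j}O_{j}$ contains all the dilations $t\operatorname{Id}$, $t > 0$.

\begin{thm}\label{main} Let $K \subset \R^{d}$ be an aperiodic self-similar set. Then
\[ \dim D(K) = \min\{1,2\dim K\}. \]
If $\dim K > 1/2$, then $D(K) \supset [0,c]$ for some $c > 0$.
\end{thm}

No separation condition is assumed, and the rotations need not commute. The conclusion $D(K) \supset [0,c]$ is the \emph{Steinhaus property}, studied for sets of positive length by A.S. Besicovitch and D.S. Miller \cite{BM}.

Aperiodicity is easy to test. Let $G$ be the closed group generated by the $O_{j}$. Dividing out the commutators and applying Pontryagin duality, one sees that aperiodicity fails exactly when $r_{j}^{i\tau} = \chi(O_{j})$ for all $j$, for some real $\tau \neq 0$ and some character $\chi$ of $G$. So, for any given rotations, it holds for all $(r_{1},\ldots,r_{q})$ outside countably many curves. If $G$ is finite or semisimple, it just says that some $\log r_{i}/\log r_{j}$ is irrational. A hypothesis of this kind is necessary: the planar set with digits $\{0,\ldots,k - 1\}^{2}$ in base $4k^{2}$ has dimension close to one for large $k$, but $\dim (K - K) < 1$.

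The proof applies to other functions than the distance.

\begin{thm}\label{main2} Let $K \subset \R^{d}$ be an aperiodic self-similar set such that $G$ is transitive on $S^{d - 1}$, and let $m \geq 2$. Let $f(x_{1},\ldots,x_{m})$ be a real $C^{1}$-function defined near a point of $K^{m}$ where none of its $m$ partial gradients vanishes. If $\dim K > 1/m$, then $f(K^{m})$ contains an interval.
\end{thm}

For example, if $d \geq 2$, the angles spanned by such a set fill an interval as soon as $\dim K > 1/3$. The exponent $1/m$ cannot be lowered, because $\dim K^{m} = m\dim K$ by \cite{Fa2}.

The dimension formula in Theorem \ref{main} is in the line of work of Y. Peres, P. Shmerkin and M. Hochman \cite{PS}, \cite{HS}; the main point is the interval. The closest earlier theorem at a sharp threshold is due to C.G. Moreira and J.-C. Yoccoz \cite{MY}, who found intervals in the differences of \emph{generic} non-linear Cantor sets in $\R$. For prescribed self-similar sets, regularity of images has been obtained from a spectral gap by A. Algom, F. Rodriguez Hertz and Z. Wang \cite{ARW}, from Diophantine conditions by Jin and T. Sahlsten \cite{JS}, and from a surplus of dimension by A. Banaji and H. Yu \cite{BY}. Our theorems do not cover the endpoint $\dim K = 1/2$, and they say nothing new about general compact sets.

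The proof has three parts. In \S4 we prove a dichotomy for unions of hyperplane slices. In \S5 we deduce that a self-similar measure has continuous projected densities along almost every \emph{entire orbit} of directions, provided that it gives little mass to planes of codimension two. Entire orbits are needed, because zooming in rotates the direction of projection. In \S6 we construct such a measure inside $K^{m}$.

\section{Acknowledgements}

Two substantial theorems are used without proof: Shmerkin's inverse theorem \cite{Sh} and O. Khalil's flattening theorem \cite{Kh}. Several ideas are also borrowed. Looking for a good direction inside the direction set of $K$ is the strategy of \cite{Or}. Comparing large slices in many directions goes back to H. Furstenberg \cite{Fu}, averaging a projection estimate along a group comes from \cite{PS} and \cite{HS}, and Corollary \ref{stable} uses the recurrent compact sets of \cite{MY}. Corollary \ref{union} and Lemma \ref{directions} are close in spirit to the estimates for spread-out families of planes by Orponen and Shmerkin \cite{OS}, and we claim no novelty for these two statements.

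\section{Definitions, and three preliminary lemmas}

We write $|E|_{r}$ for the least number of $r$-balls covering $E$, and $\pi_{\omega}(x) = \omega \cdot x$. An \emph{affine function} always has the form $h(x) = \omega \cdot x - z$ with $|\omega| = 1$. We call $\omega$ its \emph{normal} and $z$ its \emph{offset}, and we measure distances between affine functions in the coordinates $(\omega,z)$.

\begin{definition}[Uniform systems] A \emph{uniform system} on $\R^{N}$ is a finite family of at least two similitudes $\varphi_{a}(x) = \rho O_{a}x + b_{a}$, $a \in A$, with a common ratio, whose attractor $\Sigma$ has disjoint pieces $\varphi_{a}(\Sigma)$. Its dimension $s$ is given by $\# A = \rho^{-s}$. Its \emph{natural measure} $\nu$ gives mass $\rho^{sn}$ to each set $\varphi_{w}(\Sigma)$, $w \in A^{n}$, and is Ahlfors $s$-regular.
\end{definition}

\begin{lemma}\label{nonflat} If $\Sigma$ lies in no hyperplane, there is $\alpha > 0$ such that
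\[ \nu(B(x,R) \cap \{|h| \leq r\}) \lesssim (r/R)^{\alpha}R^{s}, \qquad 0 < r \leq R \leq 1, \]
for all $x$ and all affine functions $h$.
\end{lemma}

\begin{proof} There are $c > 0$ and $p$ such that every slab $\{|h| \leq c\}$ misses some $\varphi_{w}(\Sigma)$, $w \in A^{p}$. So $g(r) = \sup_{h} \nu\{|h| \leq r\}$ satisfies $g(r) \leq (1 - \rho^{sp})g(\rho^{-p}r)$ for $r \leq c$, whence $g(r) \lesssim r^{\alpha}$. Rescale this bound to the $O(1)$ pieces of size about $R$ meeting $B(x,R)$.
\end{proof}

Now let $K$ be aperiodic with $\dim K > 0$. Restricting to its affine hull preserves aperiodicity, so we assume that $K$ spans $\R^{d}$. Let $B$ be the closed unit ball. After scaling, $\psi_{j}(B) \subset B$ for all $j$, and $K \subset \frac{1}{2}B$. For a possibly empty word $v$, let $\psi_{v}$ be the corresponding composition, $\psi_{v}'$ its linear part and $r_{v}$ its ratio. Finitely many words can always be extended to words of equal ratio, by appending to each of them all the others.

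\begin{lemma}\label{subsystem} There are uniform systems consisting of maps $\psi_{v}$, with disjoint balls $\psi_{v}(B)$ and attractor in no hyperplane, whose dimensions are dense in $(0,\dim K)$.
\end{lemma}

\begin{proof} Let $0 < s < \dim K$. The covering argument of \cite[Lemma 3.4]{Or} works in $\R^{d}$ and gives finitely many words with disjoint balls and similarity dimension $s_{1} > s$. The $k$-fold concatenations of these words have only polynomially many ratios. So for large $k$ there is a family $\calW$ of $\lceil r^{-s} \rceil$ concatenations sharing a ratio $r$. Fix words $v_{0},\ldots,v_{d}$ of equal ratio whose balls are disjoint and meet no common hyperplane. The words $v_{i}w$, $w \in \calW$, give a system of the desired kind, and its dimension tends to $s$ as $k \to \infty$.
\end{proof}

\begin{lemma}\label{steer} The tuples $(c\psi'_{v_{1}},\ldots,c\psi'_{v_{m}})$, $c > 0$, are dense in $(\R_{+}G)^{m}$.
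\end{lemma}

\begin{proof} Their closure $S$ is a semigroup. If $a$ is such a tuple, equalising the ratios gives $b \in S$ with $ab \in G^{m}$. By compactness, $(ab)^{-1}$ is a limit of positive powers of $ab$, so $a^{-1} \in S$. Thus $S$ is a closed group. It contains the matrices $r_{j}O_{j}$ in each coordinate separately, and aperiodicity finishes the proof.
\end{proof}

\section{Unions of slices}

In this section $\Sigma \subset \R^{N}$, $N \geq 2$, is any bounded set. Fix numbers $\sigma > 0$, $0 < \eta \leq \min\{\sigma,1\}$, $C \geq 1$, and an increasing function $M$ with $M(u) = u^{\sigma + o(1)}$ as $u \to \infty$.

\begin{definition}[Tame vectors] A unit vector $\omega$ is \emph{tame} if for all $x \in \R^{N}$, $0 < r \leq R \leq 1$ and unit vectors $\omega' \perp \omega$, the set $S = \{y \in \Sigma \cap B(x,R) : |\omega \cdot (y - x)| \leq r\}$ satisfies
\[ |S|_{r} \leq M(R/r) \quad \text{and} \quad |\{y \in S : |\omega' \cdot (y - x)| \leq r\}|_{r} \leq C(R/r)^{\sigma - \eta}. \]
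\end{definition}

Tameness is preserved when $\Sigma$ is translated or magnified.

\begin{thm}[Part of Theorem 2.1 in \cite{Sh}]\label{inverse} Given $\kappa > 0$ and $D_{0}$, there are $D \geq D_{0}$ and $\gamma_{0} > 0$ such that the following holds for large $L$. Let $\mu_{1},\mu_{2}$ be probability measures on $2^{-LD}\Z \cap [0,1)$ with $\|\mu_{1} \ast \mu_{2}\|_{\ell^{2}} \geq 2^{-\gamma_{0}LD}\|\mu_{1}\|_{\ell^{2}}$. Then, after translating the measures, there are non-empty sets $A_{i} \subset \operatorname{spt} \mu_{i}$ with $\mu_{2}(A_{2}) \geq 2^{-\kappa LD}$, and numbers $n_{i,j}$, $0 \leq j < L$, such that
\begin{itemize}
\item[(i)] each dyadic interval of length $2^{-jD}$ meeting $A_{i}$ contains exactly $n_{i,j}$ dyadic intervals of length $2^{-(j + 1)D}$ meeting $A_{i}$;
\item[(ii)] for each $j$, either $n_{2,j} = 1$ or $n_{1,j} \geq 2^{(1 - \kappa)D}$.
\end{itemize}
\end{thm}

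\begin{lemma}\label{expand} For $0 < \e < 1/10$ there is $\gamma > 0$, independent of the implicit constants below, such that the following holds for small $r = 2^{-\ell}$. Let $h$ have a tame normal $\omega$, and let $P \subset \Sigma \cap B(0,O(1)) \cap \{|h| \lesssim r\}$ have at most one point in each dyadic $r$-cube. Let $r^{\e} \leq |\beta| \lesssim 1$ and $|\beta \cdot \omega| \leq |\beta|/2$. If $Z,Z' \subset r\Z$ are non-empty sets of diameter $O(1)$, and
\[ \#\{(z,p) \in Z \times P : \operatorname{dist}(z + \beta \cdot p,Z') \lesssim r\} \geq r^{-\sigma + \gamma}\max\{\# Z,\# Z'\}, \]
then $\# Z \geq r^{-1 + 4\e}$. The same holds uniformly for all translates of magnifications of $\Sigma$.
\end{lemma}

\begin{proof} Apply Theorem \ref{inverse} with $\kappa = \eta\e/4$ and a large $D_{0}$, and put $\gamma = \min\{\gamma_{0}/2,\kappa\}$. Losing a bounded factor, we may assume that $P$ lies in a slab of width $r$ with normal $\omega$. After a bounded rescaling and translations, $Z$ and $\beta \cdot P$ lie in $[0,1)$. Let $\mu_{1}$ and $\mu_{2}$ be the distributions of $z$ and $\beta \cdot p$, for uniform $z \in Z$ and $p \in P$, rounded to the scale $2^{-LD} \sim r$. We have $r^{-\sigma + \gamma} \lesssim \# P \leq r^{-\sigma - o(1)}$. The hypothesis and Cauchy--Schwarz give $\|\mu_{1} \ast \mu_{2}\|_{\ell^{2}} \geq r^{\gamma + o(1)}\|\mu_{1}\|_{\ell^{2}}$, so Theorem \ref{inverse} applies. If $n_{2,j} = 1$ for at most $3\e L$ indices, then $\# Z \geq \# A_{1} \geq 2^{(1 - \kappa)(1 - 3\e)LD}$, and we are done.

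Suppose otherwise, and let $P' \subset P$ be the preimage of $A_{2}$. Then $\# P' \gtrsim r^{-\sigma + \gamma + \kappa}$. Put $R_{j} = 2^{-jD}/|\beta|$. All but $\e L + O(1)$ indices satisfy $r \leq R_{j + 1} < R_{j} \leq 1$. For these, if $D_{0}$ is large, the part of $P'$ in an $R_{j}$-ball is covered by $2^{(\sigma + \kappa)D}$ balls of radius $R_{j + 1}$. If moreover $n_{2,j} = 1$, this part lies in $O(1)$ slabs of width $R_{j + 1}$ normal to $\beta$. It then also lies in $O(1)$ such slabs normal to $\beta - (\beta \cdot \omega)\omega$, so $2^{(\sigma - \eta + \kappa)D}$ balls suffice. Multiplying these bounds, and using $M$ on the remaining scales, we get $\# P' \lesssim r^{-\sigma - \kappa + 2\eta\e}$. This is a contradiction.
\end{proof}

The next two statements concern sequences of configurations with $\delta \to 0$. Implicit constants and terms $o(1)$ are uniform within each configuration, and the constants do not depend on $\delta$.

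\begin{proposition}\label{dichotomy} For every $\e > 0$ there is $J_{0}$ with the following property. Fix an integer $J \geq J_{0}$, and write $\Delta = \delta^{1/J}$. Let $\calH$ be a non-empty $\gtrsim\delta$-separated family of affine functions with tame normals. For $h \in \calH$, let
\begin{equation}\label{full} P_{h} \subset \Sigma \cap \{|h| \lesssim \delta\} \quad \text{and} \quad |P_{h}|_{\delta} \geq \delta^{-\sigma + o(1)}. \end{equation}
Then, for small $\delta$, one of the following holds.
\begin{itemize}
\item[(i)] $|\bigcup_{h} P_{h}|_{\delta} \geq \delta^{-\sigma + \e}\,\#\calH$.
\item[(ii)] There are a point $y$ and at least $\Delta^{-1 + \e}$ functions $h \in \calH$ such that their normals lie in a ball of radius $O(\Delta)$, the sets $P_{h}$ meet $B(y,O(\delta))$, and the values $h(y)$ are $\delta\Delta$-separated.
\end{itemize}
\end{proposition}

\begin{proof} We assume $\e < 1/10$ and prove the claim with $6\e$ in place of $\e$. Let $E = \lceil 1/\e \rceil$. Changing $\delta$ by a bounded factor, assume $\delta = 2^{-n}$, $n = J\ell$ and $\ell = Ek$ with $k$ an integer. All scale indices below are multiples of $k$, so there are boundedly many of them.

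\emph{Step 1: regularisation.} Consider the pairs $(h,Q)$, where $Q$ is a dyadic $\delta$-cube meeting $P_{h}$. On this set we have the variable $h$, and the following ones:
\begin{itemize}
\item $x_{a}$, the centre of the dyadic cube of side $2^{-a}$ containing $Q$;
\item $\omega^{c}$, the dyadic cube of side $2^{-c}$ containing the normal of $h$;
\item $z_{a}^{c}$, the dyadic interval of length $2^{-c}$ containing $h(x_{a})$.
\end{itemize}
Here $0 \leq a \leq n$ and $0 \leq c \leq n + \ell$. We pass to a subset of relative size $\delta^{o(1)}$ on which, for each tuple of variables, all the non-empty fibres have the same size up to a factor $\delta^{o(1)}$. (Pigeonhole the sizes of the fibres, and then repeatedly delete any fibre which has retained less than a fraction $n^{-C'}$ of its elements, with $C'$ large.) Let $H$ and $I$ denote entropy and mutual information, in bits, for the uniform measure on this subset. Then \emph{every} value of a tuple $Y$ occurs together with $2^{H(X|Y) + o(n)}$ values of a tuple $X$.

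By \eqref{full} and tameness, $H(h) \geq \log_{2} \#\calH - o(n)$ and $H(x_{n}|h) = \sigma n + o(n)$. Tameness also gives $H(x_{b}|x_{a},h) \leq \sigma(b - a) + o(n)$ for $a \leq b$, so equality holds here by the chain rule. Put
\[ \Gamma_{a} = (x_{a},\omega^{n - a},z_{a}^{n}). \]
This variable determines $h$ up to an error $O(\delta)$ on the cube centred at $x_{a}$. Tameness therefore gives $H(x_{b}|\Gamma_{a}) \leq \sigma(b - a) + o(n)$ as well. We conclude that
\begin{equation}\label{indep} H(x_{b}|\Gamma_{a}) = \sigma(b - a) + o(n) \quad \text{and} \quad I(x_{b} : h \,|\, \Gamma_{a}) = o(n). \end{equation}

\emph{Step 2: a monotone quantity.} Define
\[ R_{a} = H(z_{a}^{n + \ell} \,|\, \Gamma_{a},\omega^{n - a + \ell}) \in [0,\ell]. \]
For $a \leq b$, the variables $x_{b}$ and $\omega^{n - a + \ell}$ determine $h(x_{b}) - h(x_{a})$ up to $O(2^{-n - \ell})$. Conditioning reduces entropy, so \eqref{indep} yields
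\[ R_{b} \geq H(z_{a}^{n + \ell} \,|\, \Gamma_{a},\omega^{n - a + \ell},x_{b}) - O(1) = R_{a} - o(n). \]
If $R_{n} \geq (1 - 5\e)\ell$, then (ii) holds with $y$ a value of $x_{n}$. So we may assume that
\begin{equation}\label{unsat} R_{a} \leq (1 - 5\e)\ell + o(n) \quad \text{for all } a. \end{equation}

\emph{Step 3: uncertainty in the normal makes $R_{a}$ grow.} Let $U_{a} = H(\omega^{n - a + k}|\Gamma_{a})$ and $\gamma' = \frac{1}{2}\min\{\gamma,\e/E\}$, with $\gamma$ from Lemma \ref{expand}. We claim that, for $a \leq n - \ell$,
\begin{equation}\label{claim} R_{a + \ell} - R_{a} \leq \gamma'\ell \quad \Longrightarrow \quad U_{a} \leq \e k. \end{equation}
Suppose this fails. Abbreviate $v = \omega^{n - a + \ell}$, $z = z_{a}^{n + \ell}$, $u = x_{a + \ell}$, $z' = z_{a + \ell}^{n + \ell}$ and $V = H(v|\Gamma_{a})$. The tuples $(\Gamma_{a},u)$ and $(\Gamma_{a + \ell},\omega^{n - a})$ determine each other up to $O(1)$ choices. So, by \eqref{indep},
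\[ H(v,z,u|\Gamma_{a}) = V + R_{a} + \sigma\ell + o(n), \qquad H(u,z'|\Gamma_{a}) = \sigma\ell + R_{a + \ell} + o(n). \]
Given $(v,u)$, the variables $z$ and $z'$ also determine each other up to $O(1)$ choices. Hence
\[ H(v|\Gamma_{a},u,z') \geq V - \gamma'\ell - o(n), \quad \text{while} \quad H(v|\Gamma_{a},\omega^{n - a + k}) = V - U_{a} \leq V - 2\gamma'\ell. \]

Fix a value of $\Gamma_{a}$, and consider only the pairs $(h,Q)$ with this value. Represent each value of $v$ by the normal of one such $h$, and each interval by its left endpoint. By the last display, every triple $(v,z,u)$ shares a value of $(u,z')$ with at least $2^{V - \gamma'\ell - o(n)}$ triples $(\tilde{v},\tilde{z},u)$ with distinct $\tilde{v}$ and $|v - \tilde{v}| \geq 2^{-(n - a + k)}$. For these,
\[ \tilde{z} = z + (v - \tilde{v}) \cdot (u - x_{a}) + O(2^{-n - \ell}). \]
There are at most $2^{2V + o(n)}$ pairs $(v,\tilde{v})$, so one of them arises from at least $2^{R_{a} + (\sigma - \gamma')\ell - o(n)}$ pairs $(z,u)$. Fix it, and put $\beta = 2^{n - a}(v - \tilde{v})$. Then $2^{-\e\ell} \leq |\beta| \lesssim 1$, and $|\beta \cdot v| = |\beta||v - \tilde{v}|/2 \leq |\beta|/2$.

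In the cube centred at each $u$, choose a point of a corresponding $P_{h}$. These points lie within $O(\delta)$ of a single hyperplane with normal $v$. Let $P$ be their image under $x \mapsto 2^{a}(x - x_{a})$. Let $Z$ and $Z'$ consist of the numbers $2^{n}z$ occurring with $v$ and $\tilde{v}$, respectively; both sets have $2^{R_{a} + o(n)}$ elements. Lemma \ref{expand} now gives $R_{a} \geq (1 - 4\e)\ell - o(n)$, contrary to \eqref{unsat}. This proves \eqref{claim}.

\emph{Step 4: conclusion.} The differences $R_{a + \ell} - R_{a}$ are at least $-o(n)$, and their sum is at most $E\ell$. So at most $E/\gamma' + 1$ of them exceed $\gamma'\ell$. Also, $U_{a} \leq Nk$ for all $a$. Since $h(x_{n}) = O(\delta)$, the pair $(x_{n},\omega^{n - a})$ determines $\Gamma_{a}$ up to $O(1)$ choices. The chain rule and \eqref{claim} give
\[ H(\omega^{n}|x_{n}) \leq \sum_{a = k,2k,\ldots,n} U_{a} + O(1) \leq \e n + N(2 + 1/\gamma')\ell + O(1) \leq 2\e n, \]
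if $J_{0}$ is large. Finally, $(x_{n},\omega^{n})$ determines $h$ up to $O(1)$ choices. Thus
\[ H(x_{n}) \geq H(h,x_{n}) - 2\e n - O(1) \geq \log_{2} \#\calH + (\sigma - 3\e)n, \]
which gives (i).
\end{proof}

\begin{cor}\label{union} Let $\calH$ and $P_{h}$ be as in Proposition \ref{dichotomy}, and let $0 < t \leq 1$. Assume that $\#\calH \geq \delta^{-t + o(1)}$, and that every ball of radius $r \geq \delta$ contains $\lesssim (r/\delta)^{t}$ members of $\calH$. Then $|\bigcup_{h} P_{h}|_{\delta} \geq \delta^{-\sigma - t + o(1)}$.
\end{cor}

\begin{proof} Fix a small $\e > 0$ and $J \gg J_{0}$, and put $\Delta = \delta^{1/J}$. Regularise as in Step 1 at the scales $\Delta^{j}$, $0 \leq j \leq J$. Let $N_{j}$ be the $\Delta^{j}$-covering number of the union of the remaining sets $P_{h}$. The remaining functions contain a $\Delta^{j}$-separated family of size $\Delta^{-tj + o(1)}$. For $J_{0} \leq j < J$, apply Proposition \ref{dichotomy} to this family at the scale $\Delta^{j}$.

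In case (i), $N_{j} \geq \Delta^{-(\sigma + t - \e)j + o(1)}$. In case (ii), the slabs $\{|h| \lesssim \Delta^{j + 1}\}$ have bounded overlap in $B(y,O(\Delta^{j}))$, and each $P_{h}$ meets $\Delta^{-\sigma + o(1)}$ cubes of side $\Delta^{j + 1}$ there. By regularity, $N_{j + 1} \geq \Delta^{-(\sigma + 1 - \e) + o(1)}N_{j}$. Starting from the last $j$ for which (i) holds, or from $J_{0}$ if there is none, we get $N_{J} \geq \Delta^{-(\sigma + t - \e)(J - J_{0} - 1) + o(1)}$. Let $J \to \infty$ and then $\e \to 0$.
\end{proof}

\section{Continuous densities along orbits}

Fix a uniform system on $\R^{N}$, $N \geq 2$, with attractor $\Sigma$, dimension $s$ and natural measure $\nu$. Let $\Omega \subset S^{N - 1}$ be a non-empty compact set, and let $\tau \colon \Omega \to \R$ be Lipschitz. We assume that both are invariant under $\omega \mapsto -\omega$ and under the maps $O_{a}^{T}$. Write $\Omega_{t} = \tau^{-1}\{t\}$.

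\begin{thm}\label{density} Assume that for some $\eta \in (0,1]$,
\begin{equation}\label{codim2} \nu\{x : |\omega \cdot x - z| \leq r, \: |\omega' \cdot x - z'| \leq r\} \lesssim r^{1 + \eta} \end{equation}
for all $\omega \in \Omega$, unit vectors $\omega' \perp \omega$, $z,z' \in \R$ and $r > 0$. Then for almost every $t \in \tau(\Omega)$ there is a continuous function $p$ on $\Omega_{t} \times \R$ such that $p(\omega,\cdot)$ is the density of $\pi_{\omega}\nu$ for every $\omega \in \Omega_{t}$.
\end{thm}

Translate so that $0 \in \Sigma$, and let $B_{\Sigma}$ be a closed ball which contains $\Sigma$ in its interior and is mapped into itself by each $\varphi_{a}$. The points $x_{w} = \varphi_{w}(0)$, $w \in A^{n}$, are $\gtrsim\rho^{n}$-separated. For $w \in A^{n}$, put $h^{w} = \rho^{-n}h \circ \varphi_{w}$. If the normal of $h$ lies in $\Omega_{t}$, so does the normal of $h^{w}$. By Ahlfors regularity and self-similarity, \eqref{codim2} implies $s - 1 \geq \eta$, and it implies the second condition of tameness for every $\sigma \geq s - 1$.

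\begin{lemma}\label{tubes} Assume \eqref{codim2}. For almost every $t \in \tau(\Omega)$, we have
\begin{equation}\label{codim1} \nu\{|h| \leq r\} \leq r^{1 - o(1)} \quad \text{as } r \to 0, \end{equation}
uniformly over all $h$ with normal in $\Omega_{t}$.
\end{lemma}

\begin{proof} Let $m_{n}(t)$ be the largest number of balls $\varphi_{w}(B_{\Sigma})$, $w \in A^{n}$, met by a hyperplane with normal in $\Omega_{t}$. This is upper semicontinuous in $t$ and submultiplicative in $n$. So $m_{n}(t) = \rho^{-(\sigma(t) + o(1))n}$ for a measurable function $\sigma(t)$, and $m_{n}(t) \geq \rho^{-\sigma(t)n}$ for all $n$. We need $\sigma(t) \leq s - 1$ almost everywhere.

If this fails, Egorov's theorem gives a set $T$ of positive measure on which $\sigma(t) > s - 1$ and the convergence is uniform. Let $\sigma$ be the essential supremum of $\sigma(t)$ on $T$, and discard the null set where $\sigma(t) > \sigma$. All vectors in $\tau^{-1}(T)$ are then tame with exponent $\sigma$. If $\e_{n} \to 0$ slowly enough, the set $\{t \in T : \sigma(t) > \sigma - \e_{n}\}$ contains $\rho^{-n + o(n)}$ points which are $\rho^{n}$-separated. For each of them, take a hyperplane attaining $m_{n}(t)$, together with the corresponding points $x_{w}$. As $\tau$ is Lipschitz, Corollary \ref{union} applies with exponent $1$ and gives $s \geq \sigma + 1$. This is a contradiction.
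\end{proof}

The next proposition upgrades $L^{2}$-bounds to $L^{\infty}$-bounds. For $\chi \in C_{c}^{\infty}(\R)$, write $\chi_{r} = r^{-1}\chi(\cdot/r)$.

\begin{proposition}\label{upgrade} Let $T \subset \tau(\Omega)$ be measurable, $\chi \in C_{c}^{\infty}(\R)$ and $c > 0$. Assume that \eqref{codim2}, \eqref{codim1} and $\|\pi_{\omega}\nu \ast \chi_{\rho^{n}}\|_{2} \lesssim \rho^{cn}$ hold uniformly for $\omega \in \tau^{-1}(T)$. Then, for almost every $t \in T$, the quantity $\sup_{\omega \in \Omega_{t}} \|\pi_{\omega}\nu \ast \chi_{\rho^{n}}\|_{\infty}$ decays exponentially in $n$.
\end{proposition}

\begin{proof} The vectors in $\tau^{-1}(T)$ are tame with $\sigma = s - 1$. For $h(x) = \omega \cdot x - z$, put $e_{n}(h) = (\pi_{\omega}\nu \ast \chi_{\rho^{n}})(z)$. For $a \leq j \leq n$, self-similarity gives
\[ e_{j}(h) = \rho^{\sigma a}\sum_{w \in A^{a}} e_{j - a}(h^{w}). \]
By \eqref{codim1}, each term is at most $\rho^{-o(n)}$ in size, and at most $\rho^{-\sigma a - o(n)}$ terms are non-zero. Therefore:
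\begin{itemize}
\item[($\star$)] if $|e_{j}(h)| \geq \rho^{o(n)}$, then $|e_{j - a}(h^{w})| \geq \rho^{o(n)}$ for at least $\rho^{-\sigma a + o(n)}$ words $w \in A^{a}$.
\end{itemize}
Suppose the proposition fails. By the Borel--Cantelli lemma, along some sequence $n \to \infty$ there are sets $T_{n} \subset T$ of measure $\rho^{o(n)}$ and functions $h_{t}$, $t \in T_{n}$, with normal $\omega_{t} \in \Omega_{t}$ and $|e_{n}(h_{t})| \geq \rho^{o(n)}$.

We first enlarge this one-dimensional family. Let $\lambda = 1/(2N(s + 1))$ and $a = \lfloor \lambda n \rfloor$. Call $t$ \emph{clustered} if some interval of length $\rho^{n}$ contains $h_{t}(x_{w})$ for more than $\rho^{-(\sigma - \eta/2)a}$ words $w \in A^{a}$. By tameness, only $O(\rho^{-(\sigma - \eta)a})$ of these points $x_{w}$ lie within $\rho^{a}$ of any given plane of codimension two. So we can select $N$ of them, each at distance at least $\rho^{a}$ from the affine span of the previous ones. They determine $\pm\omega_{t}$ up to an error $O(\rho^{n - Na})$. There are at most $\rho^{-Nsa}$ possible selections, so the clustered $t$ lie in a set of measure $O(\rho^{n/2})$. We discard them.

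Let $n_{1} = n - a$. Take $\rho^{-n_{1} + o(n)}$ of the remaining parameters, $\rho^{n_{1}}$-separated. For each of them, ($\star$) gives at least $\rho^{-\eta a/2 + o(n)}$ functions $h = h_{t}^{w}$ with $\rho^{n_{1}}$-separated offsets and $|e_{n_{1}}(h)| \geq \rho^{o(n)}$. Functions coming from different parameters have $\gtrsim\rho^{n_{1}}$-separated normals.

Fix $0 < \e < \min\{c,\eta\lambda/4\}$ and a large $J$. Put $\ell = \lfloor n_{1}/(2J + 1) \rfloor$ and $\delta = \rho^{n_{1} - \ell}$, so that $\Delta = \delta^{1/J} \sim \rho^{2\ell}$. Passing to a $\delta$-separated subfamily $\calH$ of our functions costs a factor $O(\rho^{-N\ell})$. Hence $\#\calH \geq \delta^{-1 - \eta\lambda/4}$, if $J$ is large. By ($\star$), the sets
\[ P_{h} = \{x_{w} : w \in A^{n_{1} - \ell}, \: |e_{\ell}(h^{w})| \geq \rho^{o(n)}\} \]
satisfy \eqref{full}. Alternative (i) of Proposition \ref{dichotomy} is impossible, since $|\Sigma|_{\delta} \lesssim \delta^{-\sigma - 1}$.

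So (ii) holds. The ball $B(y,O(\delta))$ contains $O(1)$ points $x_{w}$, $w \in A^{n_{1} - \ell}$. For one of these words we obtain $\gtrsim \Delta^{-1 + \e}$ functions $h^{w}$ with $\Delta$-separated offsets, with normals within $O(\Delta)$ of a single $\omega \in \tau^{-1}(T)$, and with $|e_{\ell}(h^{w})| \geq \rho^{o(n)}$. By \eqref{codim1}, moving $h^{w}$ by $O(\Delta)$ changes $e_{\ell}(h^{w})$ by at most $\rho^{\ell - o(n)}$. Thus $|\pi_{\omega}\nu \ast \chi_{\rho^{\ell}}| \geq \rho^{o(n)}$ on a set of measure $\gtrsim \Delta^{\e} \sim \rho^{2\e\ell}$. As $\e < c$, this contradicts the $L^{2}$-bound.
\end{proof}

To obtain the $L^{2}$-bound, we will apply the same proposition to $\nu \times \nu$. For that measure, the $L^{2}$-bound comes from the following result.

\begin{thm}[Special case of Corollary 1.8 in \cite{Kh}]\label{flat} Let $\nu$ be a compactly supported Ahlfors $s$-regular probability measure on $\R^{N}$ satisfying the conclusion of Lemma \ref{nonflat}. For every $\e > 0$ there is $c > 0$ such that $\{|\xi| \leq R : |\hat{\nu}(\xi)| > R^{-c}\}$ has Lebesgue measure $O(R^{\e})$ for $R \geq 1$.
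\end{thm}

\begin{proof}[Proof of Theorem \ref{density}] If $\Sigma$ lay in a hyperplane, it would be covered by $O(1/r)$ sets as in \eqref{codim2}, which is absurd. So Theorem \ref{flat} applies; take $\e = 1/4$ and $c \leq 1/(4N)$. Since $\hat{\nu}$ is Lipschitz, the frequencies $R/2 \leq |\xi| \leq R$ with $|\hat{\nu}(\xi)| \geq 2R^{-c}$ are covered by $O(R^{1/2})$ unit balls. The parameters $t$ for which $\Omega_{t}$ contains the direction of such a frequency have measure $O(R^{-1/2})$. Summing over dyadic $R$, we get for almost every $t$ that
\begin{equation}\label{decay} |\hat{\nu}(u\omega)| \lesssim |u|^{-c}, \qquad u \neq 0, \: \omega \in \Omega_{t}. \end{equation}
By Lemma \ref{tubes} and Egorov's theorem, it suffices to treat a set $T$ on which \eqref{codim1} and \eqref{decay} hold uniformly.

Consider the system $\{\varphi_{a} \times \varphi_{b}\}$ with natural measure $\nu \times \nu$, the directions $\omega = (\omega_{1},\omega_{2})/\sqrt{2}$ with $\tau(\omega_{1}) = \tau(\omega_{2})$, and the parameter $\tau(\omega_{1})$. We verify the hypotheses of Proposition \ref{upgrade} on $T$, for any $\chi$ of mean zero. Condition \eqref{codim1} follows from Fubini's theorem. By Plancherel's theorem,
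\[ \|\pi_{\omega}(\nu \times \nu) \ast \chi_{r}\|_{2}^{2} \lesssim \sup_{u} \Big(|\hat{\nu}(u\omega_{1})|^{2}|\hat{\chi}(\sqrt{2}ru)|\Big) \int |\hat{\nu}(u\omega_{2})|^{2}|\hat{\chi}(\sqrt{2}ru)| \, du. \]
The supremum is $O(r^{c})$ by \eqref{decay} and $\hat{\chi}(0) = 0$, and the integral is at most $r^{-o(1)}$ by \eqref{codim1}.

For \eqref{codim2}, write $\omega' = (b\omega_{1} + v_{1},-b\omega_{2} + v_{2})$ with $v_{i} \perp \omega_{i}$, and assume by symmetry that $\kappa := |v_{1}| \geq |v_{2}|$. For fixed $x_{2}$, the admissible $x_{1}$ have measure at most $r^{1 - o(1)}$, and also $O((r/\kappa)^{1 + \eta})$. This suffices if $\kappa \geq 1/2$. Otherwise $|b| \geq 1/2$, so the two constraints confine $\omega_{2} \cdot x_{2}$ to an interval of length $O(\kappa + r)$. The total measure is then at most $r^{3/2 - o(1)}$ if $\kappa \leq r^{1/2}$, and at most $r^{1 + \eta/2 - o(1)}$ if $\kappa > r^{1/2}$. So \eqref{codim2} holds with $\eta/3$.

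Now fix $\phi \in C_{c}^{\infty}(\R)$ with integral one, and let $\chi = \phi - \phi_{1/\rho}$. With $\tilde{\chi}(u) = \chi(-u)$,
\[ \|\pi_{\omega}\nu \ast \chi_{r}\|_{2}^{2} = \iint (\chi \ast \tilde{\chi})_{r}(\omega \cdot x_{1} - \omega \cdot x_{2}) \, d\nu(x_{1}) \, d\nu(x_{2}). \]
Proposition \ref{upgrade} for $\nu \times \nu$ shows that, for almost every $t \in T$, this decays exponentially along $r = \rho^{n}$, uniformly in $\omega \in \Omega_{t}$. Split $T$ into countably many sets on which the decay is uniform, and apply Proposition \ref{upgrade} to $\nu$. Since $\chi_{\rho^{n}} = \phi_{\rho^{n}} - \phi_{\rho^{n - 1}}$, the continuous functions $(\pi_{\omega}\nu \ast \phi_{\rho^{n}})(z)$ converge uniformly on $\Omega_{t} \times \R$ for almost every $t \in T$.
\end{proof}

\begin{cor}\label{stable} Let $t$ satisfy the conclusion of Theorem \ref{density}. There is $\kappa > 0$ such that $F(\Sigma)$ contains an interval whenever $F \in C^{1}(B_{\Sigma})$ and $\sup |\nabla F - \omega| \leq \kappa$ for some $\omega \in \Omega_{t}$.
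\end{cor}

\begin{proof} Regard $p$ as a uniformly continuous function of $h$, and let $L = \operatorname{diam} \Sigma$. For every $a$,
\[ p(h) = \rho^{(s - 1)a}\sum_{u \in A^{a}} p(h^{u}). \]
The number of non-zero terms is at most
\[ \rho^{-sa}\nu\{|h| \leq L\rho^{a}\} = 2L\rho^{-(s - 1)a}(p(h) + o(1)), \]
uniformly in $h$ as $a \to \infty$. So we may fix $a$ such that $p(h) \geq 1/(8L)$ implies $p(h^{u}) \geq 1/(4L)$ for some $u \in A^{a}$.

For $z \in \R$ and $w \in A^{n}$, let $h_{w}(x) = O_{w}^{T}\omega \cdot x + \rho^{-n}(F(x_{w}) - z)$. For $u \in A^{a}$, the functions $h_{wu}$ and $(h_{w})^{u}$ differ by a constant of size at most $\kappa L\rho^{-a}$. Hence, if $\kappa$ is small, $p(h_{w}) \geq 1/(8L)$ implies $p(h_{wu}) \geq 1/(8L)$ for some $u$. Since $\max p(\omega,\cdot) \geq 1/L$, the empty word satisfies this inequality for an interval of values $z$. For these $z$, we find arbitrarily long words $w \in A^{n}$ with $p(h_{w}) > 0$, and so with $|F(x_{w}) - z| \leq L\rho^{n}$. Thus $z \in F(\Sigma)$.
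\end{proof}

\section{The case of aperiodic sets}

We return to $K$. Fix a system from Lemma \ref{subsystem} with attractor $K_{0} \subset K$, ratio $\rho_{0}$, dimension $s < 1$ and natural measure $\mu$. Let $\alpha \leq s$ be an exponent for $\mu$ from Lemma \ref{nonflat}.

\begin{definition}[Regular directions] A vector $\theta \in S^{d - 1}$ is \emph{regular} if, for Haar almost every $g \in G$, the measure $\pi_{g\theta}\mu$ has lower local dimension at least $s$ almost everywhere.
\end{definition}

If $G$ is transitive, all directions are regular by the Marstrand--Mattila projection theorem, see \cite{Ma}. In general, we can find regular directions between points of $K$.

\begin{lemma}\label{directions} Let $y_{0} \in K$. Then $(y - y_{0})/|y - y_{0}|$ is regular for $\mu$ almost every $y$.
\end{lemma}

\begin{proof} Fix $g \in G$ and $\e > 0$. Call $(x,y) \in K_{0}^{2}$ \emph{heavy} at scale $\delta$ if
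\[ \mu\{x' : |(x - x') \cdot g(y - y_{0})| \leq \delta\} \geq \delta^{s - \e}. \]
By Borel--Cantelli and Fubini, it suffices to show that the heavy pairs have $\mu \times \mu$ measure $O(\delta^{c})$ for some $c > 0$. Otherwise, along a sequence $\delta \to 0$, there is a $\delta$-separated set of $\delta^{-s + o(1)}$ points $x$, each forming heavy pairs with a set $Y_{x}$ of measure $\delta^{o(1)}$.

Let $\Sigma = K_{0} \times [-1,1]$, and let $h_{x}(y,z)$ be the normalisation of $z - x \cdot g(y - y_{0})$. By Lemma \ref{nonflat}, the normals are tame with $\sigma = s$ and $\eta = \alpha$. They depend on $x$ in a bi-Lipschitz way. Let $P_{h_{x}}$ be the part of $\{h_{x} = 0\}$ above $Y_{x}$. Corollary \ref{union}, with $t = s$, gives $|\bigcup_{x} P_{h_{x}}|_{\delta} \geq \delta^{-2s + o(1)}$. But heaviness implies that above any $\delta$-ball of $K_{0}$, this union is covered by $O(\delta^{-s + \e})$ balls of radius $\delta$. This is a contradiction.
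\end{proof}

Fix $m \geq 2$ and a tuple $\theta = (\theta_{1},\ldots,\theta_{m})$ of regular directions. Let $\Gamma$ be the set of block diagonal matrices $\gamma = (t_{1}g_{1},\ldots,t_{m}g_{m})$ with $t_{i} \in [1,2]$ and $g_{i} \in G$. Let $d\gamma$ be the product of the Lebesgue and Haar probability measures. Define
\[ \Omega = \{\pm\gamma^{T}\theta/|\gamma^{T}\theta| : \gamma \in \Gamma\} \subset \R^{md}, \qquad \tau(\omega_{1},\ldots,\omega_{m}) = |\omega_{1}|. \]
Both are invariant under $G^{m}$, and $\tau(\Omega)$ is a non-degenerate interval. For $k = 1,2$, let $\calP_{k}$ be the set of $k \times md$ matrices with orthonormal rows and first row in $\Omega$.

\begin{proposition}\label{prune} Consider the following statement: there is a uniform system of maps $\varphi = \psi_{v_{1}} \times \ldots \times \psi_{v_{m}}$, with some ratio $\rho$, such that for all $P \in \calP_{k}$ and $z \in \R^{k}$, at most a fraction $\rho^{\beta}$ of the sets $P\varphi(B^{m})$ contain $z$.
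\begin{itemize}
\item[(a)] It holds for $k = 1$ and every $0 < \beta < \min\{1,ms\}$.
\item[(b)] If $ms > 1$, it holds for $k = 2$ and some $\beta > 1$.
\end{itemize}
\end{proposition}

\begin{proof} Let $r = \rho_{0}^{p}$ with $p$ large. Let $\{\phi_{w} : w \in A\}$ be the $m$-fold product of the $p$th iterate of the system generating $K_{0}$, and let $O_{w} \in G^{m}$ be the orthogonal part of $\phi_{w}$. Fix a compactly supported continuous function $0 \leq \chi \leq 1$ which equals one on $[0,8\sqrt{m}]$. For $Q \in \calP_{k}\Gamma$ and $w \in A$, define $L(Q,w)$ by
\[ r^{L(Q,w)} = \int \chi(|Q(x' - \phi_{w}(0))|/r) \, d\mu^{m}(x'). \]
This is a bounded non-negative function, continuous in $Q$.

\emph{Step 1: an estimate on average.} We claim that for suitable $p$ and some $\beta' > \beta$,
\begin{equation}\label{average} \frac{1}{\# A}\sum_{w \in A} \int_{\Gamma} L(P\gamma,w) \, d\gamma \geq \beta' \quad \text{for all } P \in \calP_{k}. \end{equation}
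Fix $s' < s$ close to $s$, and $\e > 0$. Write $P = (P_{1},\ldots,P_{m})$ in blocks. The first row of $P_{i}$ is $c_{i}e_{i}$, where $|c_{i}| \sim 1$ and $e_{i} \in G\theta_{i}$. Let $\gamma$ and $x,x' \in K_{0}^{m}$ be independent, with laws $d\gamma$ and $\mu^{m}$. Put $u_{i} = P_{i}g_{i}(x_{i} - x_{i}')$, so that $P\gamma(x - x') = \sum t_{i}u_{i}$, and let $U = \max |u_{i}|$. The vector $g_{i}^{T}e_{i}$ has the same law as $g_{i}\theta_{i}$. So regularity gives an event $\mathcal{E}$ of probability at least $1 - \e$, depending only on $x$ and the $g_{i}$, on which
\[ \mathbb{P}_{x'}(U \leq \kappa) \lesssim_{\e} \kappa^{ms'} \quad \text{for all } \kappa > 0. \]
The constant is independent of $P$. Let $\mathcal{C}$ be the event $|\sum t_{i}u_{i}| \leq C_{1}r$, with $C_{1}$ a large constant. Varying the $t_{i}$ only, $\mathcal{C}$ has probability $\lesssim \min\{1,r/U\}$. Summing over dyadic values of $U$ gives
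\[ \mathbb{P}(\mathcal{E} \cap \mathcal{C}) \leq r^{\beta_{0} - o(1)} \]
with $\beta_{0} = \min\{1,ms'\}$.

In case (b), take $ms' > 1$ and let $V = \max_{i \neq j} |\det(u_{i},u_{j})|$. Varying the $t_{i}$ only, $\mathcal{C}$ also has probability $\lesssim r^{2}/V$. The bilinear forms $(a,b) \mapsto \det(P_{i}a,P_{j}b)$, $i \neq j$, cannot all vanish: as no $P_{i}$ is zero, their ranges would then lie in one line. By compactness, one of the forms has norm $\gtrsim 1$. Two applications of Lemma \ref{nonflat}, with slabs of width $O(r^{1/4})$, give $\mathbb{P}_{x'}(V \leq r^{1/2}) \lesssim r^{\alpha/4}$. Summing over dyadic $\kappa$,
\[ \mathbb{P}(\mathcal{E} \cap \mathcal{C}) \lesssim_{\e} r^{3/2} + \sum_{r \leq \kappa \lesssim 1} \frac{r}{\kappa}\min\{\kappa^{ms'},r^{\alpha/4}\} \lesssim r^{\beta_{0}}, \]
where now $\beta_{0} = 1 + \frac{\alpha}{4}(1 - \frac{1}{ms'}) > 1$.

In both cases, $\beta_{0}$ does not depend on $\e$. If $x \in \phi_{w}(K_{0}^{m})$, then $r^{L(P\gamma,w)} \leq \mathbb{P}_{x'}(\mathcal{C})$. By Markov's inequality, the left side of \eqref{average} is at least $(1 - \e)\beta_{0} - o(1)$ as $p \to \infty$. This proves the claim. Fix $p$, and put $\zeta = (\beta' - \beta)/5$.

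\emph{Step 2: long words with a common profile.} For $W = w_{1}\ldots w_{J} \in A^{J}$, let
\[ L_{W}(Q) = \frac{1}{J}\sum_{j = 1}^{J} L(QO_{w_{1}\ldots w_{j - 1}},w_{j}). \]
For every $Q$ and $z$, we have
\begin{equation}\label{kraft} \sum_{W \,:\, z \in Q\phi_{W}(B^{m})} (\# A)^{-J}r^{-JL_{W}(Q)} \leq 1. \end{equation}
Indeed, given a prefix $W'$, call a letter $w$ admissible if $z \in Q\phi_{W'w}(B^{m})$. Since $\|Q\| \leq 2$, the sets $QO_{W'}\phi_{w}(B^{m})$ for admissible $w$ have a union of diameter at most $8\sqrt{m}r$. So the fraction of admissible letters is at most $r^{L(QO_{W'},w)}$ for each admissible $w$. Now \eqref{kraft} follows by summing over one letter at a time, starting from the last.

The measure $d\gamma$ is invariant under right multiplication by $G^{m}$. For large $J$, at least half of the words $W$ have nearly uniform letter frequencies, and by \eqref{average} these satisfy
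\begin{equation}\label{average2} \int_{\Gamma} L_{W}(P\gamma) \, d\gamma \geq \beta' - \zeta \quad \text{for all } P \in \calP_{k}. \end{equation}
The functions $L_{W}$ are bounded and equicontinuous, uniformly in $J$. By the Arzel\`a--Ascoli theorem, there is a family $\calW$ of such words with $\#\calW \gtrsim (\# A)^{J}$, and a function $L_{\ast} = L_{W_{\ast}}$ with $W_{\ast} \in \calW$, such that $|L_{W} - L_{\ast}| \leq \zeta$ for all $W \in \calW$. From here on, implicit constants are independent of $J$.

\emph{Step 3: forcing the average.} By \eqref{average2} and equicontinuity, there are $\gamma_{1},\ldots,\gamma_{I} \in \Gamma$, independent of $J$ and with all $t_{i} \in (1,2)$, such that
\[ \frac{1}{I}\sum_{i = 1}^{I} L_{\ast}(P\gamma_{i}) \geq \beta' - 2\zeta \quad \text{for all } P \in \calP_{k}. \]
Choose neighbourhoods $\mathcal{U}_{i} \subset \Gamma$ of $\gamma_{i}$, open in $(\R_{+}G)^{m}$, on which all the functions $\gamma \mapsto L_{W}(P\gamma)$ vary by at most $\zeta$. By Lemma \ref{steer} and the compactness of $\Gamma$, there is a finite set $\mathcal{S}$ of maps $\psi_{v_{1}} \times \ldots \times \psi_{v_{m}}$, independent of $J$, with this property: for every $\gamma \in \Gamma$ and $i$, the linear part $S'$ of some $S \in \mathcal{S}$ satisfies $\gamma S' \in \R_{+}\mathcal{U}_{i}$.

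Pick $W_{1},\ldots,W_{I} \in \calW$ independently and uniformly, and form
\[ S_{1} \circ \phi_{W_{1}} \circ S_{2} \circ \phi_{W_{2}} \circ \ldots \circ S_{I} \circ \phi_{W_{I}}. \]
Here $S_{i} \in \mathcal{S}$ is chosen as a function of $W_{1},\ldots,W_{i - 1}$, so that the composition up to and including $S_{i}$ has its linear part in $\R_{+}\mathcal{U}_{i}$. Apply \eqref{kraft} to each $W_{i}$ in turn. The probability that the image of $B^{m}$ meets $P^{-1}\{z\}$ is
\[ \lesssim \prod_{i = 1}^{I} r^{J(L_{\ast}(P\gamma_{i}) - 2\zeta)} \leq r^{IJ(\beta + \zeta)}. \]
Keep only the maps with the most frequent sequence $(S_{1},\ldots,S_{I})$; this costs a bounded factor. Their images of $B^{m}$ are disjoint. Compose them on the right with one more product map, depending only on this sequence, which equalises the ratios of the $m$ coordinates. The result is a uniform system with ratio $\rho \sim r^{IJ}$, and it has the required property for large $J$.
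\end{proof}

\begin{proof}[Completion of the proofs of Theorems \ref{main} and \ref{main2}] Let $f$ be $C^{1}$ near $x \in K^{m}$, with partial gradients $\nabla_{i}f(x) = a_{i}\theta_{i}$, where $a_{i} > 0$ and the $\theta_{i}$ are regular. Fix a ball in $\R^{md}$ and a vector $\omega = \gamma^{T}\theta/|\gamma^{T}\theta| \in \Omega$. Choose long words $u_{i}$ with $x_{i} \in \psi_{u_{i}}(K)$. By Lemma \ref{steer}, they have extensions $v_{i}$ such that $\psi'_{v_{i}}$ is close to $a_{i}^{-1}t_{i}g_{i}$, up to a common scalar factor. Consequently:
\begin{itemize}
\item[($\star\star$)] some multiple $F$ of a function $f \circ (\psi_{v_{1}} \times \ldots \times \psi_{v_{m}})$ has gradient as close to $\omega$ as we wish on the given ball.
\end{itemize}
For any $\Sigma \subset K^{m}$ in the ball, $f(K^{m})$ then contains a scaled copy of $F(\Sigma)$.

Suppose $\dim K > 1/m$, and choose $s \in (1/m,1)$. Take the system from Proposition \ref{prune}(b), with attractor $\Sigma \subset K^{m}$ and natural measure $\nu$. Since $\calP_{2}G^{m} = \calP_{2}$, at most a fraction $\rho^{\beta n}$ of the generation $n$ sets $P\varphi_{w}(B^{m})$ contain a given point. The set $B^{m}$ contains the $\frac{1}{2}$-neighbourhood of $\Sigma$, so $\nu\{x : |Px - z| \leq \rho^{n}/2\} \leq \rho^{\beta n}$. This gives \eqref{codim2}. Theorem \ref{density}, Corollary \ref{stable} and ($\star\star$) show that $f(K^{m})$ contains an interval. When $G$ is transitive, all directions are regular, and Theorem \ref{main2} follows.

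For any $s$, take instead the system from Proposition \ref{prune}(a), and $F$ from ($\star\star$) with $|\nabla F - \omega| \leq \rho/(4\sqrt{m})$ on $B^{m}$. On a generation $j$ set $\varphi_{w}(B^{m})$, the function $F - z$ is within $\rho^{j + 1}/4$ of an affine function $h$ with normal $\omega$. If $j < n$ and a child $\varphi_{wa}(\Sigma)$ meets $\{|F - z| \leq \rho^{n}/4\}$, then $h$ has a zero in $\varphi_{wa}(B^{m})$. This happens for at most a fraction $\rho^{\beta}$ of the children. Hence $\nu\{|F - z| \leq \rho^{n}/4\} \leq \rho^{\beta n}$, and so $\dim f(K^{m}) \geq \min\{1,ms\}$.

Finally, let $m = 2$ and $f(x_{1},x_{2}) = |x_{1} - x_{2}|$. For every choice of $K_{0}$, Lemma \ref{directions} provides a point of $K^{2}$ where the partial gradients $\pm(x_{1} - x_{2})/|x_{1} - x_{2}|$ are regular. Letting $s \to \min\{1,\dim K\}$ gives $\dim D(K) \geq \min\{1,2\dim K\}$, and the reverse inequality holds since $\dim K^{2} = 2\dim K$. If $\dim K > 1/2$, then $D(K)$ contains an interval $[a,b]$ with $0 < a < b$, and hence all the intervals $[r_{v}a,r_{v}b]$. By aperiodicity, some $\log r_{i}/\log r_{j}$ is irrational, so the gaps in the set $\{-\log r_{v}\}$ tend to zero at infinity. These intervals therefore cover some $(0,c]$, and Theorem \ref{main} follows.
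\end{proof}

\section{Open problems}

\begin{itemize}
\item[(i)] Let $K$ be any self-similar set not contained in a line. Does $\dim (K - K) > 1$ imply that $D(K)$ contains an interval? Our proof needs a continuous parameter $\tau$ preserved by zooming in, and in general there is none.
\item[(ii)] Can $D(K)$ have positive length, if $K$ is aperiodic and $\dim K = 1/2$?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{ARW} \textsc{A. Algom, F. Rodriguez Hertz and Z. Wang}: \emph{Smooth projections of self-similar measures}, arXiv:2607.15635
\bibitem{BY} \textsc{A. Banaji and H. Yu}: \emph{Fourier transform of nonlinear images of self-similar measures: quantitative aspects}, arXiv:2503.07508
\bibitem{Ba} \textsc{B. B\'ar\'any}: \emph{On some non-linear projections of self-similar sets in $\R^{3}$}, Fund. Math. \textbf{237} (2017), pp. 83--100
\bibitem{BM} \textsc{A.S. Besicovitch and D.S. Miller}: \emph{On the set of distances between the points of a Carath\'eodory linearly measurable plane point set}, Proc. London Math. Soc. (2) \textbf{50} (1948), pp. 305--316
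\bibitem{Fa} \textsc{K. Falconer}: \emph{On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), pp. 206--212
\bibitem{Fa2} \textsc{K. Falconer}: \emph{Dimensions and measures of quasi self-similar sets}, Proc. Amer. Math. Soc. \textbf{106} (1989), pp. 543--554
\bibitem{FJ} \textsc{K. Falconer and X. Jin}: \emph{Exact dimensionality and projections of random self-similar measures and sets}, J. London Math. Soc. \textbf{90} (2014), pp. 388--412
\bibitem{Fu} \textsc{H. Furstenberg}: \emph{Intersections of Cantor sets and transversality of semigroups}, Problems in Analysis, Princeton University Press, 1970, pp. 41--59
\bibitem{GIOW} \textsc{L. Guth, A. Iosevich, Y. Ou and H. Wang}: \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), pp. 779--830
\bibitem{HS} \textsc{M. Hochman and P. Shmerkin}: \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012), pp. 1001--1059
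\bibitem{ILLLR} \textsc{K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta}: \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789
\bibitem{JS} \textsc{X. Jin and T. Sahlsten}: \emph{Diophantine conditions for absolute continuity of projections for self-similar measures}, arXiv:2611.12607
\bibitem{Kh} \textsc{O. Khalil}: \emph{Exponential mixing via additive combinatorics}, arXiv:2305.00527
\bibitem{Ma} \textsc{P. Mattila}: \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995
\bibitem{MS} \textsc{P. Mattila and P. Sj\"olin}: \emph{Regularity of distance measures and sets}, Math. Nachr. \textbf{204} (1999), pp. 157--162
\bibitem{MY} \textsc{C.G. Moreira and J.-C. Yoccoz}: \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. \textbf{154} (2001), pp. 45--96
\bibitem{OAI} \textsc{OpenAI}: \emph{The Falconer distance conjecture in all dimensions}, preprint (2026), github.com/openai/math
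\bibitem{Or} \textsc{T. Orponen}: \emph{On the distance sets of self-similar sets}, Nonlinearity \textbf{25} (2012), pp. 1919--1929; arXiv:1110.1934
\bibitem{OS} \textsc{T. Orponen and P. Shmerkin}: \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677
\bibitem{PS} \textsc{Y. Peres and P. Shmerkin}: \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems \textbf{29} (2009), pp. 201--221
\bibitem{Sh} \textsc{P. Shmerkin}: \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^{q}$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), pp. 319--391
\end{thebibliography}
\end{document}
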